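# Sharp resolvent bounds for the regularized Schrödinger equation, beyond the pressure condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aloui, Khenissi and Vodev proved a resolvent bound with a loss of $\log^2$ for the regularized Schrödinger operator in a domain with well-separated convex holes. We reduce the loss to one logarithm and show that this is optimal. The bound also holds, in every dimension, for pinched trapped sets of arbitrary pressure. The main step is a spectral gap for open quantum maps in any dimension, which we deduce from a fractal uncertainty principle for non-conformal Cantor sets.

## 1. Results

Let $O=O_1\cup\dots\cup O_N\subset\mathbb R^d$, $d\ge2$, be a disjoint union of smooth compact convex bodies with positive curvature. Let $B\supset O$ be a smooth bounded domain such that $\Omega=B\setminus O$ is connected. Let $a\in C^\infty(\overline\Omega)$ be real and nowhere zero on $\partial B$, and put
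$$A_a=-\Delta_D+ia(-\Delta_D)^{1/2}a .$$

### Known results

Aloui, Khenissi and Vodev [1], using [4, 11], proved
$$\|(A_a-\tau)^{-1}\|\le C\langle\tau\rangle^{-1/2}\log^2(2+|\tau|),\qquad |\operatorname{Im}\tau|<\sigma_0 .\tag{1}$$
They take $a$ constant near $\partial B$ and supported in a thin collar. They assume the *no-eclipse* condition, that no obstacle meets the convex hull of two others. For $N>2$ they also assume $\kappa L>N$, where $\kappa$ is the least principal curvature and $L$ the least distance between obstacles.

An extra logarithmic loss also appears for damped waves in this geometry [13]. A bound with one logarithm is known for damped waves on manifolds without boundary, under a pressure condition [6].

Spectral gaps for hyperbolic trapping are known under the pressure condition [11, 16], and slightly beyond it under pinching [17]. With no restriction on the pressure they are known:

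- in dimension two [3], including for obstacles (Vacossin [19]);
- for classes of real and complex hyperbolic manifolds (Cohen [7], Cunningham [8]);
- for linear baker's maps, including anisotropic ones [12].

I know of no such result for billiards with $d\ge3$, or for general nonlinear maps in the corresponding dimensions.

### New results

Call a billiard ray in the exterior of $O$ *trapped* if it stays in $\overline B$ for all times. We assume

**(T)** No trapped ray is tangent to $\partial O$.

The reflections of trapped rays then form a compact set $K\subset\{|\xi|<1\}\subset T^*\partial O$. Near $K$ the billiard map $F$ is a smooth symplectomorphism. It is classical that $K$ is hyperbolic, with unstable bundle $E^u$ transverse to the fibres. Put $A_n(\rho)=dF^{-n}|_{E^u(\rho)}$ and consider two conditions.

**(Pr)** The topological pressure of $\frac12\log|\det A_1|$ on $K$ is negative.

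**(Pi)** $\sup_K\|A_n\|^2\|A_n^{-1}\|<1$ for some $n\ge1$.

The pinching condition (Pi) says that the largest expansion rate along an orbit is less than twice the smallest. It always holds when $d=2$.

**Theorem 1.** *Assume (T).*

*(a) If (Pr) or (Pi) holds, there are $c,C>0$ such that*
$$\|(A_a-\tau)^{-1}\|_{L^2\to L^2}\le C\,\frac{\log(2+|\tau|)}{\langle\tau\rangle^{1/2}}\qquad\text{for}\quad|\operatorname{Im}\tau|\le c\,\frac{\langle\tau\rangle^{1/2}}{\log(2+|\tau|)} .$$

*(b) Suppose some trapped ray stays at positive distance from $\operatorname{supp}a$. Then for every large $\lambda$ there is a real $\tau$ with $\sqrt\tau\in[\lambda,\lambda+C]$ and $\|(A_a-\tau)^{-1}\|\ge c\,\tau^{-1/2}\log\tau$.*

Part (a) rests on the following spectral gap. The new case is (Pi) with $m\ge2$.

**Theorem 2.** *Let $\Sigma$ be a compact $m$-manifold and $F$ a smooth symplectomorphism between open subsets of $T^*\Sigma$. Let $K$ be a compact, totally disconnected hyperbolic set with $E^u$ transverse to the fibres. Assume (Pr) or (Pi). Then there are a neighbourhood $U$ of $K$ and $C_*,\gamma>0$ with the following property. If $M$ is a semiclassical Fourier integral operator of order zero associated with $F$, microlocalized in $U\times U$, and $\|M\|\le1+O(h)$, then for small $h$*
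$$\|M^n\|\le h^\gamma,\qquad n=\lceil C_*\log(1/h)\rceil .$$

When $d\ge3$ and both (Pr) and (Pi) fail, the problem is not settled here.

### Scope

**Theorem 2 applies to billiards.** It suffices to show that points of $K$ are determined by their itineraries. Take two trapped rays with the same itinerary, reflection points $x_j,x_j'$ and directions $e,e'$. The bounded quantity $(x_j-x_j')\cdot(e-e')$ does not decrease along flights. By strict convexity it increases by at least $c|x_j-x_j'|^2$ at each reflection. Hence $x_j-x_j'\to0$ as $j\to\pm\infty$. The quantity therefore vanishes identically, and the rays coincide.

**Theorem 1 contains (1).** The no-eclipse condition implies (T), and (Pi) holds for $d=2$. For $d\geq3$, recall that $dF|_{E^u}$ is, up to isometries, $I+\ell(H+R)$. Here $\ell$ is the flight length and $0\le H\le1/L$ is the curvature of the incoming front. The reflection term satisfies
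$$R\ge\operatorname{diag}(2\kappa/\cos\phi,\ 2\kappa\cos\phi,\dots,2\kappa\cos\phi),$$
where $\phi$ is the angle of incidence. So the unstable Jacobian is at least $(1+2\kappa L)^2$. The pressure is at most $\log(N-1)-\log(1+2\kappa L)$, which is negative under the hypotheses of [1].

**Examples with positive pressure exist in every dimension.** Take balls of small radius $\varepsilon$ centred at $(z,0)$ and $(z,1)$, where $z\in10\varepsilon\mathbb Z^{d-1}$ and $|z|\le1/100$. Let $B$ contain the convex hull of each pair consisting of a lower and an upper ball, and lie within $\varepsilon/2$ of the union of these hulls.

Segments between balls of one layer leave $\overline B$. So trapped rays alternate between the layers and are nearly vertical, and (T) holds. Every alternating itinerary occurs, as one sees by minimizing length for periodic itineraries and taking limits. All one-step expansion factors are comparable to $1/\varepsilon$. Thus (Pi) holds, while the pressure is $\frac{d-1}2\log(1/\varepsilon)+O(1)>0$.

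We use standard semiclassical calculus [20] and hyperbolic dynamics [14]. We write $Z(t)$ for the open $t$-neighbourhood of a set $Z$.

## 2. A fractal uncertainty principle

Call a compact set $X\subset\mathbb R^m$ an *affine Cantor set* with constant $C_0$ if there is a rooted tree with nonempty sets $X_w$ and Euclidean norms $|\cdot|_w$ such that:

1. At the root, $X_w=X$ and $|\cdot|_w$ is within a factor $C_0$ of the standard norm.
2. Each $X_w$ has $w$-diameter at most $C_0$. It is the union of at most $C_0$ children, at mutual $w$-distance at least $1$.
3. If $w'$ is a child of $w$, then $4|\cdot|_w\le|\cdot|_{w'}\le C_0|\cdot|_w$.

Call $Y\subset\mathbb R^m$ *affinely $\nu$-porous* if, for every centred ellipsoid $E$ and every $\xi$, some $\xi'\in\xi+E$ satisfies $(\xi'+\nu E)\cap Y=\emptyset$. This property is invariant under invertible affine maps.

**Lemma 3.** *An affine Cantor set $Y$ is affinely $\nu$-porous with $\nu=1/(5C_0^2)$.*

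*Proof.* We may assume there is a point $z\in Y\cap(\xi+E/2)$. Let $w$ be the first vertex with $z\in Y_w$ and $\ell:=\max_E|\cdot|_w\ge4C_0$, and let $e\in E$ attain this maximum. Then $z+e/2$ is at $w$-distance at least $\ell/4$ from $Y_w$. If $w$ is the root, take $\xi'=z+e/2$.

Otherwise $\ell\le4C_0^2$. Take $\xi'\in[z,z+e/2]$ at $w$-distance exactly $1$ from $Y_w$. Since $\operatorname{dist}_w(Y_w,Y\setminus Y_w)\ge4$, we have $\operatorname{dist}_w(\xi',Y)=1>\nu\ell$. ∎

The next lemma bounds the mass inside a region by the mass in a surrounding collar. It uses the logarithmic integral, as in Beurling's gap theorem.

**Lemma 4.** *Let $Z\subset\{|x|\le C_0\}$ and $\mathcal C=Z(1)\setminus Z(1/4)$. Suppose $\operatorname{supp}\hat f\subset Y(2)$ with $Y$ affinely $\nu$-porous. Then for every $\varepsilon>0$*
$$\|f\|_{L^2(Z(1/4))}\le C_\varepsilon\|f\|_{L^2(\mathcal C)}+\varepsilon\|f\|,$$
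*where $C_\varepsilon$ depends only on $\varepsilon,m,C_0,\nu$.*

*Proof.* Let $G$ be the Fourier transform of $1_{Z(1/2)}f$, and let $d(\xi)=\operatorname{dist}(\xi,Y)$. For $t\ge1$ put
$$\chi_t=1_{Z(1/2)}*(t/\pi)^{m/2}e^{-t|x|^2}.$$
Outside $\mathcal C$ we have $|\chi_t-1_{Z(1/2)}|\le Ce^{-t/32}$. Also $|\hat\chi_t(\xi)|\le Ce^{-|\xi|^2/4t}$, so Young's inequality gives $\|\widehat{\chi_tf}\|_{L^2(d>t)}\le Ce^{-t/32}\|f\|$. Therefore
$$\|G\|_{L^2(d>t)}\le C\|f\|_{L^2(\mathcal C)}+Ce^{-t/32}\|f\|.$$
With $W=\min(d,T)/64$, integration in $t$ gives
$$\|e^WG\|\le Ce^{T/64}\|f\|_{L^2(\mathcal C)}+C\|f\|,\tag{2}$$
where $C$ is independent of $T\ge2$.

For a unit vector $e$, the function $s\mapsto G(\xi+se)$ is entire, of type at most $C_0+1$, and bounded on $\mathbb R$. Apply the submean inequality for its log-modulus on $|s|=1$, then the Poisson inequality in each half-plane, and average over $e$. This gives
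$$\log|G(\xi)|\le C+\int\log|G(\xi+\zeta)|\,d\sigma(\zeta).$$
Here $\sigma$ is a fixed probability measure with density at least $c|\zeta|^{-m-1}$ on $|\zeta|\ge1$.

By porosity, each annulus $t\le|\zeta|\le2t$ with $1\le t\le T$ contains a ball of radius $ct$ on which $W(\xi+\zeta)\ge ct$. Hence $\int W(\xi+\zeta)\,d\sigma\ge c\log T$. Jensen's inequality now gives
$$|G(\xi)|^2\le CT^{-2c}\int|e^WG|^2(\xi+\zeta)\,d\sigma(\zeta).$$
Integrating in $\xi$, we get $\|G\|\le CT^{-c}\|e^WG\|$. Insert (2) and take $T$ large. ∎

We now iterate over scales, in the spirit of [3].

**Proposition 5.** *Let $X$ be an affine Cantor set and $Y$ affinely $\nu$-porous. There are $C,\gamma_0>0$, depending only on $m,C_0,\nu$, such that for $R\ge1$ and $0<\delta<1$*
$$\operatorname{supp}\hat f\subset Y(R)\quad\Longrightarrow\quad\|f\|_{L^2(X(\delta))}\le CR\,\delta^{\gamma_0}\|f\|.$$

*Proof.* Put $d_w(x)=\operatorname{dist}_w(x,X_w)$, $V_w=\{d_w<1\}$ and $V_w'=\{d_w<1/4\}$. The sets $V_{w'}$ of the children of $w$ are disjoint and lie in $V_w'$. Let $\mathcal V_k$ be the union of the $V_w$ of generation $k$, with $\mathcal V_{-1}=\mathbb R^m$, and put $I_k=\int_{\mathcal V_k}|f|^2$.

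Let $k_1$ be the least integer with $4^{k_1}\ge C_0R$, and let $w$ have generation $k\ge k_1$. Use affine coordinates in which $|\cdot|_w$ is standard and $0\in X_w$. In these coordinates $\hat f$ is supported within distance $1$ of an affine image of $Y$.

Fix a Schwartz function $\phi$ with $\operatorname{supp}\hat\phi\subset\{|\xi|<1\}$ and $|\phi|\ge1$ on $\{|x|\le C_0+1\}$. Fix $\ell$ with $4^\ell\ge4C_0$. Lemma 4 applied to $\phi f$ gives
$$\int_{V_w'}|f|^2\le C_\varepsilon\int_{V_w\setminus V_w'}|f|^2+\varepsilon\int|f|^2(1+d_w)^{-\ell}.\tag{3}$$

To sum the last terms, fix $x$ and let $j\le k$ be maximal with $x\in\mathcal V_j$. Classify the vertices $w$ of generation $k$ by the last generation $l\le j$ at which an ancestor's set $V$ contains $x$, with $l=-1$ if there is none. For a given $l$ there are at most $C_0^{k-l}$ vertices, and each has $1+d_w(x)\ge4^{k-l-1}$. Thus $\sum_w(1+d_w(x))^{-\ell}\le C4^{j-k}$.

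Summing (3) with a small fixed $\varepsilon$, we obtain
$$I_{k+1}\le C_\varepsilon(I_k-I_{k+1})+\frac14\sum_{j=-1}^k4^{j-k}I_j,\qquad k\ge k_1 .$$
Put $\vartheta=(C_\varepsilon+\frac12)/(C_\varepsilon+1)\in[\frac12,1)$. The bound $I_k\le\vartheta^{k-k_1}\|f\|^2$ is trivial for $k\le k_1$, and follows for larger $k$ by induction. Finally $\vartheta^{-k_1}\le CR$, and $X(\delta)\subset\mathcal V_k$ when $C_0^{k+1}\delta\le1$. ∎

## 3. Proof of Theorem 2

### 3.1. Coding

Fix a metric on $\Sigma$ and use its lift to measure $E^u$. Replacing $F$ and $M$ by fixed powers, we may assume $\|A_1\|<1/4$ on $K$. Under (Pi) we may also assume $\|A_1\|^{2-4\alpha}\|A_1^{-1}\|<1$ for some $\alpha\in(0,1/4)$.

Being expansive and totally disconnected, $K$ is a subshift. By shadowing, it lies in an arbitrarily close locally maximal hyperbolic set that is a subshift of finite type. The hypotheses persist, by continuity of $E^u$ and upper semicontinuity of pressure. We replace $K$ by this set.

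Choose $r$ small, and then a Markov partition $K=\bigsqcup K_i$ into clopen sets of diameter much smaller than $r$. Near the projection of each $K_i$ use normal coordinates on $D=\{|x|<r\}$. A point $\rho$ has *past* $p=(i_0,i_1,\dots)$ if $F^{-j}\rho\in K_{i_j}$ for all $j\geq0$. The set $K_p$ of such points lies on a local unstable manifold
$$\Lambda_p=\{(x,d\Phi_p(x)):x\in\overline D\}.$$
Distinct pasts with the same first letter give disjoint leaves.

The graph transform provides classes $\mathcal G_i$ of phases modulo constants with the following properties.

- $\mathcal G_i$ is bounded in $C^\infty(\overline D)$ and has small diameter in $C^2$. It contains $\Phi_p+\xi\cdot x$ for $p$ beginning with $i$ and $\xi$ small.
- For an allowed transition from $j$ to $i$, $F$ maps the graph of an element of $\mathcal G_j$ across the graph of an element of $\mathcal G_i$. This transform contracts $\|d\Phi-d\Phi'\|_\infty$ by a factor of at most $1/2$.
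- The maps $g:\overline D\to\frac12D$ induced by $F^{-1}$ between these graphs are bounded in $C^\infty$, and $dg$ is as close as we wish to $A_1|_{K_i}$.

We may therefore choose $s_i<\mu_i<1/4$ and $q_i$ such that, with a fixed margin, the singular values of $dg$ lie in $(s_i,\mu_i)$ and $|\det dg|^{1/2}<q_i$. For a word $w=(i_0,\dots,i_n)$, let $s_w,\mu_w,q_w$ be the products over its letters. We can arrange that
$$\sum_wq_w\le Ce^{-cn}\ \text{ under (Pr)},\qquad\mu_i^{2-4\alpha}\le s_i\ \text{ under (Pi)}.\tag{4}$$

We will repeatedly use *interpolation*: a function that is bounded in $C^\infty$ and is $O(\delta)$ in $C^0$ is $O(\delta^{1-\eta})$ in every $C^k$, for every $\eta>0$.

### 3.2. Propagation of Lagrangian states

This step follows [11, 16]. Let $U$ be a disjoint union of sufficiently small neighbourhoods of the $K_i$. Then $M=\sum M_{ij}+O(h^\infty)$, summed over allowed transitions from $j$ to $i$. Put $M_w=M_{i_0i_1}\cdots M_{i_{n-1}i_n}$.

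**Lemma 6.** *Fix $C'$ and $\ell$. Let $n\le C'\log(1/h)$, $\Phi\in\mathcal G_{i_n}$, and $b\in C_c^\infty(D)$ with $\|b\|_{C^k}\le C_kh^{-C'-k/4}$ for all $k$. Let $\Phi'$ be the graph transform of $\Phi$ along $w$, and $G$ the composite of the maps $g$. Then*
$$M_w(be^{i\Phi/h})=b'e^{i\Phi'/h}+O_{L^2}(h^\ell),\qquad\operatorname{supp}b'\subset\tfrac12D\cap G^{-1}(\operatorname{supp}b).$$
*If $b$ is bounded in $C^\infty$, then $\|b'\|_{C^k}\le C_kq_w$.*

*Proof.* By stationary phase, one step replaces the amplitude $b$ by $\sum_{l<J}h^l(L_lb)\circ g$, with error $O(h^J\|b\|_{C^{2J+k_0}})$. Here $k_0$ depends only on $m$, $L_l$ is a differential operator of order $2l$, and $L_0$ is a function of modulus at most $(1+o(1))|\det dg|^{1/2}$.

Iterate, keeping the coefficients $b_l$ of $h^l$ for $l<J$. Since $g$ is a contraction, one step multiplies $\|d^kb_l\|_\infty$ by at most $\sup|L_0|$, apart from terms with smaller $l$, or the same $l$ and smaller $k$. Induction on $(l,k)$ gives
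$$\|b_l\|_{C^k}\le C_{k,l}\,q_w\|b\|_{C^{k+2l}},$$
because the margin in $q_i$ absorbs powers of $n$. The accumulated error is $O(h^{J/2-C})$ with $C$ independent of $J$. Take $J$ large. ∎

Let $\|v\|=1$. By Fourier inversion, microlocally near $K_j$ we can write
$$v=\int c(\xi)\,b(x)\,e^{i(\Phi_p+\xi\cdot x)/h}\,d\xi,\qquad\int|c|\le Ch^{-m/2},\tag{5}$$
with $b$ a fixed cutoff, $p$ a fixed past and $\xi$ small. Hence $\|M_w\|\le Ch^{-m/2}(q_w+h^\ell)$. Under (Pr), summing over $w$ and using (4) proves Theorem 2. From now on we assume (Pi).

### 3.3. The linear structure of nearby leaves

The first assertion below is nonstationary linearization, as in [18].

**Lemma 7.** *For $\rho\in K_p$ there are coordinates $\psi_\rho:\Lambda_p\to E^u(\rho)\simeq\mathbb R^m$, uniformly smooth with uniformly smooth inverses, in which $F^{-1}$ is linear. The sets $X_\rho=\psi_\rho(K_p)$ are affine Cantor sets with a uniform constant. The same holds for stable manifolds.*

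*Proof.* Take uniformly smooth charts $\kappa_\rho:\Lambda_p\to E^u(\rho)$, centred at $\rho$ and tangent to the identity. Put
$$\psi_\rho=\lim_{n\to\infty}A_n(\rho)^{-1}\circ\kappa_{F^{-n}\rho}\circ F^{-n}.$$
Consecutive terms differ by $A_n^{-1}Q_n\circ F^{-n}$, where $Q_n$ is uniformly smooth and vanishes to second order at $F^{-n}\rho$. Let $w=(i_0,\dots,i_n)$. By interpolation the difference is $O(s_w^{-1}\mu_w^{2-\alpha})$ in every $C^k$, which is summable by (4).

The limit is tangent to the identity and conjugates $F^{-1}$ to $A_1$. It is a chart once $r$ is small. For $\rho,\rho'\in K_p$, conjugating $\psi_{\rho'}\psi_\rho^{-1}$ by $F^{-n}$ bounds its second derivative by $Cs_w^{-1}\mu_w^2\to0$. So these transition maps are affine. They are nearly isometric, since the $K_i$ are small.

Now partition $K_p$ by the future itinerary $u$ of length $n$, and pick $\rho_u$ in each piece. The affine map $L_u=\psi_{F^n\rho_u}F^n\psi_\rho^{-1}$ sends the corresponding piece of $X_\rho$ onto $X_{F^n\rho_u}$. For a large constant $C$, the norms $|z|_u=C|dL_uz|$ have the three required properties. Indeed, distinct $K_i$ are a positive distance apart, and each step expands by a factor between $4$ and a constant.

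The symplectic form identifies $dF|_{E^s}$ with the transpose of $A_1$, so the same argument applies to stable manifolds. ∎

We regard $\psi_\rho$ as a function on $D$.

**Lemma 8.** *For $\rho\in K_p$ there is an affinely $\nu$-porous set $Y_\rho$, with $\nu$ uniform, with the following property. Let $p$ and $p'$ both begin with $w=(i_0,\dots,i_n)$, and put $\varphi=\Phi_{p'}-\Phi_p$. Then $\|d\varphi\|_\infty\le C\mu_w$, and*
$$\varphi=\mathrm{const}+y\cdot\psi_\rho+R,\qquad y\in Y_\rho,\quad\|R\|_{C^k}\le C_ks_w^{1+\alpha}.\tag{6}$$
*If $w$ is their longest common initial word, then also*
$$\inf|d\varphi|\ge cs_w,\qquad\|d\varphi\|_{C^k}\le C_k\inf|d\varphi|.\tag{7}$$

*Proof.* Let $\varphi_j$ be the difference of phases after deleting the first $j$ letters of both pasts. Let $g_j$ be the maps $g$ along $p$. At each step, let $\zeta$ be the fibre coordinate measured from the leaf belonging to $p$. Since $F^{-1}$ is symplectic and preserves $\{\zeta=0\}$,
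$$F^{-1}(x,\zeta)=\big(g_j(x)+O(|\zeta|),\ dg_j(x)^{-T}\zeta+O(|\zeta|^2)\big).$$
Substitute $\zeta=d\varphi_j(x)$. The function $r_j=\varphi_j-\varphi_{j+1}\circ g_j$ then satisfies
$$|dr_j(x)|\le C\big(|d\varphi_j(x)|+\|d^2\varphi_{j+1}\|_\infty\big)|d\varphi_j(x)|.\tag{8}$$
The bracket is small, so
$$s_{i_j}|d\varphi_{j+1}(g_jx)|\le|d\varphi_j(x)|\le\mu_{i_j}|d\varphi_{j+1}(g_jx)|.\tag{9}$$
Thus $\|d\varphi_j\|_\infty\le Ct_j$, where $t_j=\mu_{i_j}\cdots\mu_{i_n}$. By (8) and interpolation, $\|dr_j\|_{C^1}\le Ct_j^{2-\alpha}$.

With $G_j=g_{j-1}\circ\dots\circ g_0$ we have
$$\varphi=\varphi_n\circ G_n+\sum_{j<n}r_j\circ G_j .$$
In the coordinates of Lemma 7, $G_j$ is linear with norm at most $C\mu_w/t_j$. Therefore
$$\|d^2(\varphi\circ\psi_\rho^{-1})\|_\infty\le C\sum_{j\le n}(\mu_w/t_j)^2t_j^{2-\alpha}\le C\mu_w^{2-\alpha}.\tag{10}$$

To identify the linear part, let $\rho'\in K_{i_0}$ be the point where $W^s_{\rm loc}(\rho)$ meets $\Lambda_{p'}$. By transversality $|\rho'-\rho|\le C\mu_w$. At the projection of $\rho'$ we have $d\varphi=\zeta(\rho')$. Taylor expansion shows that the gradient of $\varphi\circ\psi_\rho^{-1}$ at the corresponding point is
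$$L_\rho\psi^s_\rho(\rho')+O(\mu_w^2).$$
Here $\psi_\rho^s$ is the stable coordinate, and $L_\rho$ is an invertible linear map depending only on $\rho$.

Put $Y_\rho=L_\rho\psi_\rho^s(W^s_{\rm loc}(\rho)\cap K_{i_0})$. It is affinely porous by Lemmas 3 and 7. By (10) and interpolation, the remainder in (6) is $O(\mu_w^{2-2\alpha})$ in every $C^k$. By (4), $\mu_w^{2-2\alpha}\le s_w^{1+\alpha}$.

If $w$ is the longest common word, disjointness of leaves and compactness give $\inf|d\varphi_n|\ge c$. Then (9) gives the first part of (7). By (6), $|y|\le C\inf|d\varphi|$, and the second part follows. ∎

### 3.4. Conclusion

Let $n=\lceil2\log_2(1/h)\rceil$. Splitting according to the middle letter gives
$$M^{2n}=\sum_iM_i^+M_i^-+O(h^\infty).$$
Here $M_i^-$ is the sum of the $M_w$ with $i_0=i$, and $M_i^+$ is the sum of those with $i_n=i$. Each equals $M^n$ composed with a microlocal cutoff, up to $O(h^\infty)$, so $\|M_i^\pm\|\le C$.

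Fix $i$ and a unit vector $v$, and apply Lemma 6 to (5). By contraction and interpolation, each resulting phase differs from some $\Phi_p$ by a constant plus $O_{C^k}(h)$. Absorb this difference in the amplitude and integrate in $\xi$:
$$M_i^-v=\sum_pb_pe^{i\Phi_p/h}+O_{L^2}(h).\tag{11}$$
There are at most $h^{-C}$ terms, $b_p\in C_c^\infty(\frac12D)$, and $\|b_p\|_{C^k}\le C_kh^{-C}$ with the exponent $C$ independent of $k$.

Define $\varepsilon<1/5$ by $(1-\varepsilon)(1+\alpha)=1$, and put $\delta=h^{\varepsilon/2}$. Group the pasts in (11) by their shortest initial word $w$ with $s_w\le h^{1-\varepsilon}$, and write the sum as $\sum_wv_w$.

For each $w$ choose a past $p_w$ beginning with $w$ and a point $\rho_w\in K_{p_w}$. Let $0\le\theta_w\le1$ be a cutoff equal to $1$ within $\delta$ of the projection of $K_{p_w}$, supported within $2\delta$ of it, with $\|\theta_w\|_{C^k}\le C_k\delta^{-k}$.

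*Localization.* We claim that $M_i^+(1-\theta_w)v_w=O(h^\infty)$. Apply Lemma 6 to each term $(1-\theta_w)b_pe^{i\Phi_p/h}$ and each word in $M_i^+$. The set $G(D)$ lies within $C4^{-n}$ of the projection of $K_p$. By Lemma 8 and the local product structure, $K_p$ lies within $C\mu_w\le Ch^{2/5}\ll\delta$ of $K_{p_w}$. So $\theta_w=1$ on $G(D)$, and the amplitude $b'$ vanishes.

*Orthogonality.* If $p$ and $p'$ belong to different groups, their longest common word $w'$ has $s_{w'}>h^{1-\varepsilon}$. By (7), each integration by parts in the inner product of the two terms gains $h^\varepsilon/\delta=h^{\varepsilon/2}$, even with the cutoffs inserted. Hence
$$\sum_w\|v_w\|^2=\Big\|\sum_wv_w\Big\|^2+O(h^\infty)\le C,\qquad\Big\|\sum_w\theta_wv_w\Big\|^2=\sum_w\|\theta_wv_w\|^2+O(h^\infty).$$

*Uncertainty.* Within a group, the remainder in (6) is $O_{C^k}(h)$. In the coordinate $z=\psi_{\rho_w}(x)$ we therefore have
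$$e^{-i\Phi_{p_w}/h}v_w=\sum_p\tilde b_p(z)e^{iy_p\cdot z/h},\qquad y_p\in Y_{\rho_w},\quad\|\tilde b_p\|_{C^k}\le C_kh^{-C}.$$
For any $\eta>0$, this function has Fourier support within $h^{-\eta}$ of $h^{-1}Y_{\rho_w}$, up to an error $O_{L^2}(h^\infty)$. The cutoff $\theta_w$ is supported in $X_{\rho_w}(C\delta)$. Proposition 5 gives
$$\|\theta_wv_w\|\le Ch^{-\eta}\delta^{\gamma_0}\|v_w\|+O(h^\infty).$$

Take $\eta=\varepsilon\gamma_0/4$. The three steps give $\|M^{2n}\|\le C(h^\eta+h)$, which proves Theorem 2. ∎

## 4. The upper bound

Put $P=-h^2\Delta$ and $\Lambda=\log(1/h)$, and extend $a$ smoothly to $\mathbb R^d$. The extra logarithm in (1) disappears because sources in the damped region cost only $\sqrt\Lambda$. On closed manifolds this idea appears in [6], using an estimate of Datchev and Vasy.

**Proposition 9.** *Assume (T), and (Pr) or (Pi). Let $v\in H^2(\Omega)\cap H_0^1(\Omega)$ vanish near $\partial B$ and satisfy $(P-1)v=h(f+a\phi)$. Then for small $h$*
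$$\|v\|\le C\Lambda\|f\|+C\sqrt\Lambda\,(\|\phi\|+\|av\|).$$

*Proof.* Extend $v$ by zero outside $B$ and put $f_1=f+a\phi$. Let $\nu$ be the normal pointing out of $O$. Let $\mathcal N$ be a self-adjoint pseudodifferential operator on $\partial O$, compactly microlocalized in $\{|\xi|<1\}$, with symbol $(1-|\xi|^2)^{-1/4}$ near $K$. Put $g=\mathcal Nh\partial_\nu v$.

Choose self-adjoint pseudodifferential operators with $\chi_0^2+\chi_1^2=1+O(h)$. We take $\chi_0$ microlocalized in a sufficiently small neighbourhood of $K$, and $\chi_1$ microlocally zero near $K$.

*Step 1: propagation.* We have
$$\|h\partial_\nu v\|\le C(\|v\|+\|f_1\|),\quad\|\chi_1g\|\le C(\|f_1\|+h\|v\|),\quad\|v\|\le C(\|\chi_0g\|+\|f_1\|).\tag{12}$$
The first bound follows from Rellich's identity.

For the second, note that the ray through any point of $\{|\xi|<1\}\setminus K$ reaches the complement of $\overline B$, where $v=0$. The exterior Dirichlet wave group propagates singularities along billiard rays [15]. So Duhamel's formula bounds $v$, microlocally at interior points of this ray, by $C\|f_1\|+O(h^\infty)\|v\|$. Green's formula against a truncated geometric optics solution transfers this bound to $g$. A finite partition of unity completes the argument.

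If the third bound failed, there would be a sequence with $h\to0$, $\|v\|=1$, $f_1\to0$ and $\chi_0g\to0$. Its semiclassical measure is a probability measure invariant under the billiard flow. At a transverse reflection it is the flow-out of the measure of the Neumann data [5, 10]. Being supported in $\overline B$, it is carried by trapped rays. It vanishes on these because $\chi_0g\to0$, a contradiction.

*Step 2: reduction to the boundary.* By (T), geometric optics applies along the segments from $\rho$ to $F\rho$, for $\rho$ near $K$ (compare [9]). It gives a uniformly bounded operator $E:L^2(\partial O)\to L^2(\mathbb R^d\setminus O)$, microlocalized on these segments, and a Fourier integral operator $T$ associated with $F$. For $\psi$ microlocalized near $K$ they satisfy, modulo $O(h^\infty)$,
$$(P-1)E\psi=iha^2E\psi,\qquad E\psi|_{\partial O}=\mathcal N(\psi-T\psi).\tag{13}$$
The term $\mathcal N\psi$ is the departing trace, and the arriving trace defines $T$. Consequently
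$$\mathcal Nh\partial_\nu E\psi=i(\psi+T\psi)+O(h)\|\psi\|.$$
Green's formula for $E\psi$ then gives the flux identity
$$\|T\psi\|^2+\|aE\psi\|^2=(1+O(h))\|\psi\|^2.\tag{14}$$
Green's formula for the pair $v$, $E\chi_0\psi$ gives
$$\chi_0g=\chi_0T^*g+\chi_0E^*\big(f+a(\phi+iav)\big)+O(h^\infty)(\|v\|+\|f_1\|).$$

Put $G=\chi_0g$ and $M=\chi_0T\chi_0$. Define a row operator and a vector by
$$S=(\chi_0T^*\chi_1,\ \chi_0E^*a),\qquad b=(\chi_1g,\ \phi+iav).$$
Then
$$G=M^*G+Sb+e,\qquad\|e\|\le C\|f\|+Ch(\|v\|+\|f_1\|).\tag{15}$$
By (14), $M^*M+SS^*\le1+Ch$.

*Step 3: iteration.* Take $n\asymp\Lambda$ as in Theorem 2, so that $\|M^n\|\le1/2$. Telescoping gives $\sum_{j<n}M^{*j}SS^*M^j\le2$. Thus the row $(S,M^*S,\dots,M^{*(n-1)}S)$ has norm at most $\sqrt2$, and
$$\Big\|\sum_{j<n}M^{*j}Sb\Big\|\le\sqrt{2n}\,\|b\|.$$
Iterating (15) gives $\|G\|\le C\sqrt n\,\|b\|+Cn\|e\|$. Combine this with (12) and absorb the term $Cnh\|v\|$. ∎

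**Proof of Theorem 1(a).** Let $(A_a-h^{-2})u=f$, and now let $P=-h^2\Delta_D$ on $\Omega$. Then
$$(P-1)u+ih\,aP^{1/2}au=h^2f .$$
Pair with $u$ and take real and imaginary parts:
$$\|P^{1/2}u\|^2\le\|u\|^2+h^2\|f\|\|u\|,\qquad\|P^{1/4}au\|^2\le h\|f\|\|u\|.$$
The first bound and the equation give $\|(P-1)au\|\le Ch(\|u\|+h\|f\|)$. Since $1+t^{1/2}\le C(t^{1/4}+|t-1|)$ for $t\ge0$, the spectral theorem yields
$$\delta:=\|au\|+\|P^{1/2}au\|\le C(h\|f\|\|u\|)^{1/2}+Ch\|u\|+Ch^2\|f\|.$$

Choose $\theta\in C_c^\infty(B)$ with $a\ne0$ on $\overline\Omega\cap\operatorname{supp}(1-\theta)$, and put $v=\theta u$. Then
$$(P-1)v=h(h\theta f+a\phi),\qquad\phi=-i\theta P^{1/2}au+(ha)^{-1}[P,\theta]u,$$
and $\|\phi\|+\|av\|+\|u-v\|\le C\delta$. Proposition 9 gives
$$\|u\|\le C\Lambda h\|f\|+C(\Lambda h\|f\|\|u\|)^{1/2}+Ch\sqrt\Lambda\,\|u\|.$$
Hence $\|u\|\le C\Lambda h\|f\|$. As $A_a-\tau$ is Fredholm of index zero, this proves the bound for large positive $\tau$.

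For $\tau\le0$ it follows from $\operatorname{Re}\langle(A_a-\tau)u,u\rangle\ge(c+|\tau|)\|u\|^2$. An eigenfunction with real eigenvalue has $au=0$, and so vanishes by unique continuation. The bound therefore holds on all of $\mathbb R$, and a Neumann series extends it to the stated region. ∎

**Corollary 10.** *Under the hypotheses of Theorem 1(a), put $\mathsf D=(-\Delta_D)^{1/2}$ and $u(t)=\int_0^te^{i(t-s)A_a}f(s)\,ds$. Then*
$$\Big\|\frac{\mathsf D}{\log(2+\mathsf D)}\,u\Big\|_{L^2(\mathbb R_+\times\Omega)}\le C\|f\|_{L^2(\mathbb R_+\times\Omega)} .$$

For $L^2$ forcing, this replaces the loss of $\varepsilon$ derivatives in [1] by one logarithm.

*Proof.* Let $\tau$ be real and $v=(A_a-\tau)^{-1}f$. Then $\|\mathsf Dv\|^2\le|\tau|\|v\|^2+\|f\|\|v\|$. Moreover
$$\frac{x}{\log(2+x)}\le C\,\frac{\langle\tau\rangle^{1/2}+x}{\log(2+|\tau|)},\qquad x\ge0 .$$
By Theorem 1(a), $\|\mathsf D\log(2+\mathsf D)^{-1}v\|\le C\|f\|$ uniformly in $\tau$. Apply Plancherel's theorem in time, as in [1]. ∎

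## 5. The lower bound

We prove Theorem 1(b) by propagating a coherent state for a logarithmic time, as in [2].

Let $\rho_j=F^j\rho_0$ and $t_j$ be the reflection points and times of the given ray, with $t_0=0$. Since $a=0$ near the ray, we use (13) and (14) with $a=0$. Let $\psi_0$ be a normalized coherent state at $\rho_0$.

For $j\le c\Lambda$ with $c$ small, Egorov's theorem shows that $T^j\psi_0$ is microlocalized within $h^{1/4}$ of $\rho_j$. By (14), its norm is $1+o(1)$. Let $e_j=ET^j\psi_0$, cut off to a thin fixed neighbourhood of the $j$-th segment. This cutoff changes it by $O(h^\infty)$.

Choose uniformly smooth real functions $s_j$ that equal the time parameter along the $j$-th segment and are constant on $\partial O$ near its two ends. Then
$$\nabla s_j\cdot(-ih\nabla)e_j=e_j+O_{L^2}(h^{1/4}).$$
Take $0\ne\chi\in C_c^\infty(0,1)$ and $n=c'\Lambda$ with $c'$ small. For $\omega$ in a fixed interval $[0,C_1]$, put
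$$u_\omega=\sum_j\chi(s_j/n)\,e^{i\omega s_j}e_j .$$
By (13) the boundary traces cancel in pairs. After an $O(h^\infty)$ correction, $u_\omega$ satisfies the Dirichlet condition and $au_\omega=0$. Moreover
$$(P-1-2h\omega)u_\omega=-\frac{2ih}n\sum_j\chi'(s_j/n)\,e^{i\omega s_j}e_j+O_{L^2}(nh^{5/4}).$$

At each point $x$, the values $s_j(x)$ with $e_j(x)\ne0$ and $j$ of a given parity are uniformly separated. Outside a small fixed neighbourhood of $\partial O$ they are all uniformly separated, and each $e_j$ has mass bounded below there. For $C_1$ large, Ingham's inequalities give
$$\int_0^{C_1}\|u_\omega\|^2d\omega\ge cn,\qquad\int_0^{C_1}\|(P-1-2h\omega)u_\omega\|^2d\omega\le\frac{Ch^2}n .$$
So for some $\omega$ we have $u_\omega\ne0$ and
$$\|(A_a-\tau)u_\omega\|\le\frac C{h\Lambda}\|u_\omega\|,\qquad\tau=h^{-2}+2\omega h^{-1}.$$
Taking $h=1/\lambda$ proves Theorem 1(b). ∎
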